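\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks[3]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\wh}{\widehat}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Band}{\mathcal{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Haldane's length scale at large spin]{Haldane's length scale in the large-spin asymptotics of the Heisenberg antiferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

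\begin{abstract}
We prove a Poincar\'e inequality for the large-spin fluctuations of block spins in the ground state of the spin-$J$ antiferromagnetic Heisenberg chain, and deduce that N\'eel correlations of order $J^2$ persist to distance $e^{(\pi-\epsilon)J}$. It follows that the spectral gap is at most $e^{-(\pi-o(1))J}$, with the exponent predicted by Haldane, and that an interchain coupling $e^{-(2\pi-\epsilon)J}$ produces long-range order.
\end{abstract}

\maketitle

\section{Introduction}

A quantum spin of large magnitude $J$ is close to a classical unit vector \cite{Lieb}, and its small deviations from that vector are close to a harmonic oscillator. Michoel and Nachtergaele \cite{MN} formulated the second statement as a central limit theorem for products of coherent states, valid for arbitrary polynomials in the fluctuation operators. They used it to justify the spin wave approximation for Hamiltonians that have such a product as a ground state; see also \cite{MN2}, and \cite{CS,CG} for the free energy of the ferromagnet.

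The antiferromagnetic chain is the basic example in which the large-spin limit is more delicate. Its ground state is not a product, and the spin wave correction to the order parameter diverges logarithmically with the length \cite{Anderson}. Each dyadic range of wavelengths tilts the spins by a mean square angle of order $1/J$. Over distances exponential in $J$ the tilts add up to angles of order one, so there is no direction around which to expand, and the interaction of the spin waves matters at leading order. Haldane \cite{Haldane} identified this regime with the $O(3)$ sigma model at coupling $2/J$, whose effective coupling grows with the distance according to Polyakov's law \cite{Polyakov}. He concluded that for integer $J$ the correlation length $\xi_J$ and the spectral gap $\Delta_J$ satisfy
\begin{equation}\label{eq:haldane}
 \xi_J=e^{(\pi+o(1))J},\qquad \Delta_J=e^{-(\pi+o(1))J}.
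\end{equation}
Numerical results agree well with this \cite{TK,NTS}. The perturbative regime below $\xi_J$ is discussed in \cite{GMA}.

Rigorous results on the gap have concerned other aspects of Haldane's picture. For half-odd-integer spin the gap closes as the chain becomes long \cite{LSM,AL}. For $J=1$ a computer-assisted proof of a uniform gap has recently been given \cite{OAI1,Lu}. For the classical two-dimensional $O(N)$ models there are recent proofs of exponential decay \cite{OAI2,DHY} and, for $N=4$, of the asymptotics of the mass \cite{OAI3}. These do not apply to the quantum chain, whose coherent-state path integral has complex weights. The closest earlier tool is the infrared bound \cite{FSS,DLS} in its ground state form \cite{NP,KLS}. It bounds the staggered structure factor near zero momentum by $(\sqrt6+o(1))J/|q|$, and so yields N\'eel correlations up to distance $e^{(\pi/\sqrt6-\epsilon)J}$. It does not see the running of the coupling, and misses the exponent in \eqref{eq:haldane}.

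The purpose of this paper is to reach Haldane's exponent. We show that for every $t<1$ and all large $J$ the ground state $\omega$ satisfies
\[
 (-1)^r\omega(S_0\cdot S_r)\ge c(t)J^2\qquad\text{for }0\le r\le e^{t\pi J}.
\]
This gives one side of each formula in \eqref{eq:haldane}, namely $\xi_J\ge e^{(\pi-o(1))J}$ and $\Delta_J\le e^{-(\pi-o(1))J}$. We do not prove the opposite inequalities. They would contain the Haldane conjecture for large integer spin, and our method does not distinguish between integer and half-odd-integer $J$.

Section \ref{sec:setup} contains the statement and the two estimates on which the proof rests. One bounds the energy of a state created by a polynomial in the spins. The other is an infrared bound for a polynomial in the imaginary-time history of a single spin. Both are expressed through the gradient of the polynomial, and they have matching constants. Their proofs are in Appendix \ref{sec:app}.

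In Section \ref{sec:blocks} we build nonlinear block spins along the chain and along the time axis, and show that the two constructions agree as $J\to\infty$. This lets us apply both estimates to the same observable. The limit is described by a hierarchy of random probability measures.

The main step is taken in Section \ref{sec:flow}. These measures satisfy a Poincar\'e inequality whose constant is exactly the variance given by spin wave theory. We apply it to block spins that are projected back to the unit sphere after each averaging. The curvature of the sphere then produces Polyakov's recursion as an upper bound on the effective coupling. No cluster expansion or effective action is needed.

Section \ref{sec:applications} gives two applications. The first is to the gap and the correlation length. The second is to arrays of weakly coupled chains, for which we obtain N\'eel order down to interchain coupling $e^{-(2\pi-\epsilon)J}$.

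\section{Mathematical setup and preliminary estimates}\label{sec:setup}

Fix $d\ge1$, let $L$ be even, and place a spin $J\in\frac12\mathbb N$ at each site of $\Lambda=(\Z/L\Z)^d$. The Hamiltonian is
\begin{equation}\label{eq:H}
 H=\sum_{x\in\Lambda}\Bigl(S_x\cdot S_{x+e_1}+\gamma\sum_{i=2}^d S_x\cdot S_{x+e_i}\Bigr),\qquad 0<\gamma\le1.
\end{equation}
The single chain is the case $d=1$, in which $\gamma$ plays no role. The ground state $\Omega$ is unique and is a singlet \cite{LM}. Let $E_0$ be its energy and $\omega=(\Omega,\,\cdot\;\Omega)$. Put
\[
 n_x=(-1)^{x_1+\dots+x_d}S_x/J,\qquad K=(H-E_0)/J .
\]
For an integer $y$ we write $n_y$ for $n_{ye_1}$, and we set $g(r)=\omega(n_0\cdot n_r)$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $d\ge1$ and $0<t<1$ there are $c>0$ and $J_0<\infty$ such that, if $J\ge J_0$, $L\ge e^{\pi J}$ and $\gamma\le1/J$, then
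\[
 g(r)\ge c\qquad\text{for all }0\le r\le e^{t\pi J}.
\]
\end{theorem}

The proof is completed at the end of Section \ref{sec:flow}. Until then, and in the appendix, we assume that $J$ is large, $L\ge e^{\pi J}$ and $\gamma\le1/J$.

Let $U$ be the translation by $2e_1$. Since $H$ is a real matrix and $\Omega$ is nondegenerate, $U\Omega=\Omega$. The \emph{spectral measure} of a vector is its joint spectral measure for $U=e^{iq}$ and $K=E$, where $q\in(-\pi,\pi]$ and $E\ge0$.

Let $Q$ be a real polynomial in commuting variables $w_y=(w_y^1,w_y^2,w_y^3)$, with $|y|<L/2$. We denote by $\|Q\|_1$ the sum of the absolute values of its coefficients, and by $\|Q\|_{1,y}$ the same sum over the monomials that involve $w_y$. Put
\[
 \sigma(Q)^2=\sum_y\|Q\|_{1,y}^2 .
\]
The shift $\sh$ acts by $w_y\mapsto w_{y+1}$, and $Q^-$ is the mirror image of $Q$ under $w_y\mapsto w_{-y}$. The self-adjoint operator $\wh Q$ is obtained by substituting $n_y$ for $w_y$ and averaging each monomial over the orderings of its factors.

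Our polynomials depend on $J$, but they are always \emph{bounded}, meaning that their degrees and their norms $\|\cdot\|_1$ are bounded uniformly in $J$. Constants $C$ may depend on these bounds and on $d$, but not on $J$, $L$ or $\gamma$. The commutation relations give
\begin{equation}\label{eq:order}
 \|\wh Q\|\le\|Q\|_1,\qquad
 \bigl\|\wh{QQ'}-\wh Q\,\wh{Q'}\bigr\|\le\frac CJ\sum_y\|Q\|_{1,y}\|Q'\|_{1,y}.
\end{equation}
We call $Q$ \emph{odd} if it changes sign under $(w^1,w^2,w^3)\mapsto(w^1,-w^2,-w^3)$, applied at all sites.

The first lemma collects consequences of the variational principle, of reflection positivity, and of the valence bond representation \cite{LDA,AN}.

\begin{lemma}\label{lem:basic}
\textup{(i)} $\|(\wh{\sh Q}-\wh Q)\Omega\|\le CJ^{-1/2}$.

\textup{(ii)} We have $g\ge0$, and the sequence $g(1),g(3),\dots,g(L-1)$ is log-convex. Moreover $g(r')\le g(r)+CJ^{-1/2}$ for $0\le r\le r'<L/2$.

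\textup{(iii)} If $Q$ is odd and $Q,Q'$ depend on disjoint sets of sites, then
\[
 |\omega(\wh Q\,\wh{Q'})|\le C\sum_{y,y'}\|Q\|_{1,y}\|Q'\|_{1,y'}\,g(y'-y).
\]
\end{lemma}

The next estimate controls motion in time. We write $\nabla_y$ for the gradient in $w_y$.

\begin{proposition}[Energy bound]\label{pro:energy}
With $D=\sum_y|\nabla_yQ+\nabla_{y+1}Q|^2$, we have
\begin{align}
 (\wh Q\Omega,K\wh Q\Omega)&\le\frac1{2J}\,\omega(\wh D)+CJ^{-3/2}\sigma(Q)^2\le\frac{C'}J\sigma(Q)^2,\label{eq:energy}\\
 \bigl\|[\wh Q,e^{-\tau K}]\bigr\|&\le C\sigma(Q)\sqrt{\tau/J}\qquad(\tau\ge0).\label{eq:comm}
\end{align}
\end{proposition}

Its counterpart for motion in space involves time-ordered expectations. For $\tau_1\le\dots\le\tau_k$ these are defined by
\[
 \langle O_1(\tau_1)\cdots O_k(\tau_k)\rangle
 =(\Omega,O_ke^{-(\tau_k-\tau_{k-1})K}\cdots O_2e^{-(\tau_2-\tau_1)K}O_1\Omega),
\]
and they are extended symmetrically and multilinearly. Let $P$ be a bounded real polynomial in $z_0,\dots,z_{T-1}\in\R^3$. We write $P[y]$ for the result of the substitution $z_i\mapsto\int_i^{i+1}n_y(\tau)\,d\tau$. For a bounded polynomial $B$ in the variables $w_y$, $1\le y\le L/8$, put
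\[
 \langle X\rangle_B=\Re\bigl\langle X\;\wh{B^-}(0)\,\wh B(0)\bigr\rangle .
\]

\begin{proposition}[Nonlinear infrared bound]\label{pro:ir}
For integers $1\le x\le L/8$,
\begin{multline*}
 \langle P[0]^2\rangle_B-\langle P[0]P[2x]\rangle_B
 \le\frac xJ\sum_i\bigl\langle\nabla_iP[0]\cdot\nabla_iP[1]\bigr\rangle_B\\
 +Cx\Bigl(\frac{\sigma(P)^2}{J^2}+\|\sh B-B\|_1+\frac1L\Bigr).
\end{multline*}
\end{proposition}

For linear $P$ and $B=1$ this is a position-space form of the bound of \cite{DLS}. As in \cite{FSS}, the constant comes from a canonical commutation relation. The weight $B$ will allow us to condition on fluctuations of much longer wavelength.

\section{Block spins in space and in imaginary time}\label{sec:blocks}

Fix $0<t<1$ and an integer $N$, and set
\[
 \delta=t/N,\qquad M=\lceil e^{\pi\delta J}\rceil,\qquad R_j=M^j\quad(0\le j\le N),\qquad\lambda=\lceil\log J\rceil .
\]
Then $R_N\ge e^{t\pi J}$, and $R_N/L$ is exponentially small in $J$. We work along a sequence of parameters $(J,L,\gamma)$ with $J\to\infty$. The sign $\approx$ means that the difference tends to zero in norm, uniformly over the stated range of any parameters. We write $Q\sim Q'$ if $\wh Q\Omega\approx\wh{Q'}\Omega$. By \eqref{eq:order}, this relation is preserved under multiplication by bounded polynomials.

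We define \emph{expressions} recursively. They do not depend on $J$. An expression of level $0$ is a real polynomial on $\R^3$. An expression of level $j+1$ is a symbol
\[
 F=f(\overline G_1,\dots,\overline G_m),
\]
where $f$ is a real polynomial and $G_1,\dots,G_m$ are expressions of level $j$. Sums and products of expressions of level $j$ are again of level $j$.

For each $J$, an expression of level $j$ determines a polynomial in $z_0,\dots,z_{R_j-1}$, as follows. If $G$ has level $j$, put
\[
 \av_kG=\frac1k\sum_{l=0}^{k-1}G(z_{lR_j},\dots,z_{(l+1)R_j-1}),
\]
and interpret $\overline G$ as $\av_MG$. The polynomial of a level $j$ expression $F$ is bounded, is invariant under $i\mapsto R_j-1-i$, and satisfies $\|F\|_{1,i}\le C/R_j$. In particular $\sigma(\av_kF)^2\le C/(kR_j)$.

For expressions of equal level we define an expression $\Gamma(F,F')$. At level $0$ it is $\nabla F\cdot\nabla F'$. At higher levels,
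\begin{equation}\label{eq:Gamma}
 \Gamma\bigl(f(\overline G),f'(\overline{G'})\bigr)
 =\sum_{p,p'}\partial_pf(\overline G)\,\partial_{p'}f'(\overline{G'})\;\overline{\Gamma(G_p,G'_{p'})}.
\end{equation}
We abbreviate $\Gamma(F)=\Gamma(F,F)$. Induction and the chain rule give the exact identity of polynomials
\begin{equation}\label{eq:grad}
 \Gamma(F,F')=R_j\sum_i\nabla_iF\cdot\nabla_iF'.
\end{equation}

An expression $F$ of level $j$ has two realizations as an operator. Along the chain we set $z_i=w_{2i}$ and obtain $\wh F$. Along the time axis we expand $F[0]$ and replace each product $n_0^{a_1}(\tau_1)\cdots n_0^{a_k}(\tau_k)$, $\tau_1\le\dots\le\tau_k$, by
\[
 e^{-(R_j-\tau_k)K}n_0^{a_k}\cdots e^{-(\tau_2-\tau_1)K}n_0^{a_1}e^{-\tau_1K}.
\]
We call the result $\bF$. It has bounded norm, and it is self-adjoint by the symmetry $i\mapsto R_j-1-i$.

We also need \emph{two-site expressions}, which are built in the same way from polynomials in $(z,z')\in\R^6$. For these, $\bF$ is defined by realizing $z$ at site $0$ and $z'$ at site $1$, and $\wh F$ is defined by setting $z'=z$. By the recursion \eqref{eq:Gamma},
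\[
 \Gamma'(F)=R_j\sum_i\nabla_iF(z)\cdot\nabla_iF(z')
\]
is a two-site expression, and it reduces to $\Gamma(F)$ when $z'=z$.

We first rewrite the infrared bound in spectral form.

\begin{lemma}\label{lem:spectral}
Let $F$ be an expression of level $j$ and let $G=\Gamma'(F)$. Let $\Phi$ be a bounded polynomial in $w_y$, $1\le y\le L/8$, such that $\|\sh\Phi-\Phi\|_1\le\epsilon$ and $\max_y\|\Phi\|_{1,y}\le\epsilon$, where $\epsilon\le1$. Put $A=\Phi^-\Phi$, and let $\mu'$ be the spectral measure of $\wh A\,\bF\Omega$. Then, for integers $m\ge1$ and $1\le x\le L/8$, and with $T=mR_j$,
\begin{multline*}
 \int\frac{1-\cos qx}{1+TE/2}\,d\mu'
 \le\frac x{JT}\Bigl[\Re(\wh A^{\,2}\Omega,\bG\Omega)+C\bigl(J^{-1}+\sqrt{\epsilon T}\bigr)\Bigr]\\
 +C\Bigl(\frac1m+\sqrt{\epsilon T}+\epsilon x+\frac xL\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Apply Proposition \ref{pro:ir} with $P=\av_mF$ and $B=\Phi^2$. By \eqref{eq:order}, $\wh{B^-}\wh B=\wh A^{\,2}+O(\epsilon)$. Since $\sigma(A)^2\le C\epsilon$, \eqref{eq:order} and \eqref{eq:comm} show that $\wh A$ commutes up to $O(\sqrt{\epsilon T})$ with each $n_y^a$ and with $e^{-\tau K}$ for $\tau\le T$. The same then holds for $\bF$, $\bG$ and their translates. Also $\|[\wh A,U^x]\|\le C\epsilon x$.

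The sum of gradients in Proposition \ref{pro:ir} is therefore
\[
 \frac1{m^2R_j}\sum_{l=0}^{m-1}\Re(\Omega,\bG e^{-lR_jK}\wh{B^-}\wh B\,\Omega)
 =\frac1T\Bigl[\Re(\wh A^{\,2}\Omega,\bG\Omega)+O(\sqrt{\epsilon T})\Bigr].
\]

Next expand $P[0]P[2x]$ as an average over pairs $(l,l')$ of time blocks. The pairs with $l=l'$ contribute $O(1/m)$. For $l\ne l'$, we move one factor $\wh A$ next to each copy of $\bF$. The corresponding expectation becomes
\[
 \int\cos(qx)\,e^{-(|l-l'|-1)R_jE}\,d\mu'+O(\sqrt{\epsilon T}+\epsilon x).
\]
The same formula with $x=0$ applies to $P[0]^2$. It remains to note that
\[
 \frac1{m^2}\sum_{l\ne l'}e^{-(|l-l'|-1)\eta}+\frac1m\ge\frac1{m^2}\sum_{l,l'}e^{-|l-l'|\eta}\ge\frac1{1+m\eta/2}.
\]
The last step is the Cauchy--Schwarz inequality: for $\eta>0$, the entries of the inverse of the positive matrix $(e^{-|l-l'|\eta})$ add up to $1+(m-1)\tanh(\eta/2)$.
\end{proof}

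The following proposition identifies the two realizations.

\begin{proposition}\label{pro:transfer}
Let $F$ be an expression of level $j\le N$, and fix $p\ge1$.

\textup{(a)} $\bF\Omega\approx\wh F\Omega$. This also holds for two-site expressions.

\textup{(b)} $U^x\wh F\Omega\approx\wh F\Omega$ for $|x|\le\lambda^pR_j$.

\textup{(c)} If $j<N$, then $e^{-\tau K}\wh F\Omega\approx\wh{\av_kF}\,\Omega$ for $R_{j+1}/\lambda\le\tau\le R_{j+1}$ and $M/\lambda^p\le k\le M$. In particular $\av_kF\sim\overline F$ for these $k$.
\end{proposition}

\begin{proof}
At level $0$, (b) follows from Lemma \ref{lem:basic}(i), because $\lambda^pJ^{-1/2}\to0$. For (a), use \eqref{eq:comm} to move all factors $e^{-\tau K}$, $\tau\le1$, onto $\Omega$. Then apply \eqref{eq:order} and Lemma \ref{lem:basic}(i).

Assume (a) at a level $j<N$. We prove (c) at level $j$, and (a) and (b) at level $j+1$. Apply Lemma \ref{lem:spectral} with $\Phi=1$, $\epsilon=0$, $m=\lfloor M/\lambda\rfloor$ and $x\le\lambda^pR_{j+1}$. Its right side tends to zero. For $\tau\ge R_{j+1}/\lambda$ we have $e^{-2\tau E}\le(1+TE/2)^{-1}$. Together with (a), this gives
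\begin{equation}\label{eq:lowmom}
 U^xe^{-\tau K}\wh F\Omega\approx e^{-\tau K}\wh F\Omega\qquad(|x|\le\lambda^pR_{j+1}).
\end{equation}
Averaging over $x=0,R_j,\dots,(k-1)R_j$ yields $e^{-\tau K}\wh F\Omega\approx e^{-\tau K}\wh{\av_kF}\,\Omega$. By \eqref{eq:energy},
\[
 \bigl\|(1-e^{-\tau K})\wh{\av_kF}\,\Omega\bigr\|^2\le\frac{C\tau}{JkR_j}\le\frac{C\lambda^p}J .
\]
This proves (c). Taking $k=M$ and using \eqref{eq:lowmom} gives (b) for the expression $\overline F$. Taking sums and products gives (b) for every expression of level $j+1$.

For (a) it suffices to consider a product $F=\overline G_1\cdots\overline G_m$. Then $\bF$ is an average over the positions $l_1,\dots,l_m\in\{0,\dots,M-1\}$ of $m$ time blocks. Apart from a fraction $O(1/\lambda)$ of the choices, the numbers $l_1,\dots,l_m,M$ differ pairwise by at least $1+M/\lambda$. After relabeling, such a choice contributes
\[
 e^{-\tau_mK}\bG_m\cdots e^{-\tau_1K}\bG_1\Omega,\qquad R_{j+1}/\lambda\le\tau_i\le R_{j+1}.
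\]
By (a) and (c) at level $j$, we have $e^{-\tau_1K}\bG_1\Omega\approx\wh{\overline G_1}\Omega$. Since $\sigma(\overline G_1)^2\le C/R_{j+1}$, the operator $\wh{\overline G_1}$ commutes with all the remaining factors up to $O(J^{-1/2})$, by \eqref{eq:order} and \eqref{eq:comm}. We move it to the left and repeat the argument with $\bG_2$. After $m$ steps we obtain $\wh F\Omega$, up to an error that tends to zero.
\end{proof}

We now take the classical limit. Let $X_0$ be the unit sphere in $\R^3$, and let $X_{j+1}$ be the space of probability measures on $X_j$ with the weak topology. These spaces are compact and metrizable. With the rule $\overline G(\xi)=\xi(G)=\int G\,d\xi$, each expression of level $j$ defines a continuous function on $X_j$. By induction and the Stone--Weierstrass theorem, these functions are dense in $C(X_j)$.

\begin{proposition}[Classical limit]\label{pro:limit}
Along a subsequence, there are rotation invariant probability measures $\Prob_j$ on $X_j$, $0\le j\le N$, such that $\omega(\wh F)\to\int F\,d\Prob_j$ for every expression $F$ of level $j$. If $Y_j$ denotes the support of $\Prob_j$, then $\xi(Y_j)=1$ for every $\xi\in Y_{j+1}$.
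\end{proposition}

\begin{proof}
Let $(z_i)$ be random unit vectors with density proportional to $\omega(\bigotimes_i|z_i\rangle\langle z_i|)$, where $|z_i\rangle$ is the coherent state at site $2i$. For bounded polynomials $F$, the expectation of $F(z)$ differs from $\omega(\wh F)$ by $o(1)$; this is the usual coherent state calculus \cite{Lieb}. Taking empirical measures $j$ times in succession maps $(z_0,\dots,z_{R_j-1})$ to a point of $X_j$, at which every expression takes the value of its polynomial. Let $\Prob_j$ be a weak limit of the law of this point.

Translation invariance gives $\int\xi(G)\,d\Prob_{j+1}=\int G\,d\Prob_j$. Hence the closed set $\{\xi:\xi(Y_j)=1\}$ has full $\Prob_{j+1}$-measure, and so it contains $Y_{j+1}$.
\end{proof}

\section{Fluctuations of block spins and the running coupling}\label{sec:flow}

In spin wave theory, the modes with wavelength between $R_j$ and $R_{j+1}$ give each transverse component of $n$ the variance $(\log M)/(\pi J)\approx\delta$. A Gaussian measure of variance $\delta$ satisfies the Poincar\'e inequality with constant $\delta$. We show that the same inequality holds for the fluctuations in the actual ground state, at every level of the hierarchy.

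\begin{theorem}[Poincar\'e inequality]\label{thm:poincare}
For $0\le j<N$, every $\xi\in Y_{j+1}$ and every expression $F$ of level $j$,
\begin{equation}\label{eq:poincare}
 \xi(F^2)-\xi(F)^2\le\delta\,\xi(\Gamma(F)).
\end{equation}
\end{theorem}

\begin{proof}
Write $R=R_j$ and $R'=R_{j+1}$. Let $\phi=f(\overline G_1,\dots,\overline G_m)$ be any expression of level $j+1$, and put
\[
 V=\int\phi^4\bigl(\xi(F^2)-\xi(F)^2\bigr)\,d\Prob_{j+1},\qquad
 Z=\int\phi^4\,\xi(\Gamma(F))\,d\Prob_{j+1}.
\]
The functions $\phi^4$ are dense among the nonnegative continuous functions, and both sides of \eqref{eq:poincare} are continuous in $\xi$. It is therefore enough to prove that $V\le\delta Z$.

\emph{Step 1: the weight.} Define
\[
 \Phi=f(G_1^\sharp,\dots,G_m^\sharp),\qquad G^\sharp=\frac1{2R'}\sum_{y=1}^{2R'}\sh^yG,\qquad A=\Phi^-\Phi .
\]
The hypotheses of Lemma \ref{lem:spectral} hold with $\epsilon=C/R'$. By Lemma \ref{lem:basic}(i) and Proposition \ref{pro:transfer}(b) at level $j$, we have $G^\sharp\sim\overline G$. The mirror image of $G^\sharp$ is a translate of $G^\sharp$ by $O(R')$ sites, so the same results at level $j+1$ give $(G^\sharp)^-\sim\overline G$. Thus $A\sim\phi^2$.

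For an expression $G$ of level $j$, Proposition \ref{pro:transfer}(b) applied to $\phi^4$ allows us to replace $G$ by $\overline G$ in $(\wh{\phi^4}\Omega,\wh G\Omega)$. Therefore
\begin{equation}\label{eq:weighted}
 \omega(\wh{A^2G})\longrightarrow\int\phi^4\,\xi(G)\,d\Prob_{j+1}.
\end{equation}

Let $v=\wh{AF}\,\Omega$ and $v'=\wh A\,\bF\Omega$, with spectral measures $\mu$ and $\mu'$. By Proposition \ref{pro:transfer}(a), $v\approx v'$. Put $\theta=Rq$ and
\[
 \Band=\{(q,E):\lambda^5/M\le|\theta|\le\lambda^{-2}\}.
\]

\emph{Step 2: the variance is carried by $\Band$.} By \eqref{eq:weighted}, the total mass of $\mu$ tends to $\int\phi^4\xi(F^2)\,d\Prob_{j+1}$.

We have $U^xv\approx v$ for $1\le x\le\lambda^3R$. The average of $1-\cos qx$ over these $x$ is at least $\frac12$ when $|\theta|>\lambda^{-2}$. Hence $\mu(|\theta|>\lambda^{-2})\to0$.

For small $\theta$ we use $D_k(\theta)=k^{-1}\sum_{l=0}^{k-1}e^{il\theta}$ with $k=\lceil M/\lambda^6\rceil$. It tends to $1$ uniformly on $|\theta|<\lambda^5/M$. By Proposition \ref{pro:transfer}(c), $D_k(\theta)v\approx\wh{\phi^2\overline F}\,\Omega$. Hence $\mu(|\theta|<\lambda^5/M)\le\int\phi^4\xi(F)^2\,d\Prob_{j+1}+o(1)$. Subtracting, we find
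\begin{equation}\label{eq:V}
 V\le\mu(\Band)+o(1).
\end{equation}

In the next two steps we sum over the integers $k$ in $I=[\lambda,M/\lambda^4]$. They satisfy
\begin{equation}\label{eq:log}
 \sum_{k\in I}\frac1{Jk}\le\pi\delta+o(1).
\end{equation}
On $\Band$, the set $I_\theta=\{k:\lambda^{-1/2}\le k|\theta|\le\lambda^{1/2}\}$ is contained in $I$. We have $\sum_{k\ge1}2(1-\cos k\theta)/k^2=\pi|\theta|-\theta^2/2$, and the terms outside $I_\theta$ contribute $O(|\theta|\lambda^{-1/2})$. Thus, uniformly on $\Band$,
\begin{equation}\label{eq:fourier}
 \sum_{k\in I_\theta}\frac{2(1-\cos k\theta)}{k^2}=(1+o(1))\,\pi|\theta| .
\end{equation}

\emph{Step 3: the energy bound.} For $k\in I$ let $Q=k^{-1}\sum_{l=0}^{k-1}\sh^{2lR}(AF)$. Then $\wh Q\Omega=D_k(\theta)v$ and $\sigma(Q)^2\le C/(kR)$. We apply \eqref{eq:energy} to $Q$.

Since $\sigma(A)^2\le C/R'$, the terms of $D$ in which a derivative falls on a translate of $A$ have total norm at most $C(kRR')^{-1/2}=o(1/(kR))$. In the other terms, only even sites have a nonzero gradient, and the $k$ translates of $F$ depend on disjoint sets of sites. By \eqref{eq:grad}, these terms add up to $2k^{-2}R^{-1}\sum_l\sh^{2lR}(A^2\Gamma(F))$. Using \eqref{eq:weighted}, we obtain
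\[
 \int E\,|D_k(\theta)|^2\,d\mu\le\frac{Z+o(1)}{JkR},
\]
uniformly for $k\in I$. Now use $|D_k(\theta)|^2\ge2(1-\cos k\theta)/(k\theta)^2$, multiply by $R$, and sum over $k$. By \eqref{eq:log} and \eqref{eq:fourier},
\begin{equation}\label{eq:time}
 \int_\Band\frac E{|q|}\,d\mu\le\delta Z+o(1).
\end{equation}

\emph{Step 4: the infrared bound.} For $k\in I$, apply Lemma \ref{lem:spectral} with $x=kR$ and $T=\lambda kR$. The square bracket there equals $Z+o(1)$, by Proposition \ref{pro:transfer}(a) and \eqref{eq:weighted}. After multiplication by $\lambda/k$, the lemma gives
\[
 \int\frac{2(1-\cos k\theta)}{k^2}\,\frac{d\mu'}{RE+2/(\lambda k)}
 \le\frac{Z+o(1)}{Jk}+\frac C{k^2}+\frac{C\lambda^{3/2}}{\sqrt{kM}} .
\]
The sum over $k\in I$ of the last two terms is $O(\lambda^{-1/2})$. For $k\in I_\theta$ we have $2/(\lambda k)\le2|\theta|\lambda^{-1/2}$. With $h=E/|q|+2\lambda^{-1/2}$, it follows from \eqref{eq:log} and \eqref{eq:fourier} that
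\begin{equation}\label{eq:space}
 \int_\Band h^{-1}\,d\mu'\le\delta Z+o(1).
\end{equation}

Finally, $v\approx v'$ and the Cauchy--Schwarz inequality give
\[
 \mu(\Band)\approx|(v,1_\Band v')|\le\Bigl(\int_\Band h\,d\mu\Bigr)^{1/2}\Bigl(\int_\Band h^{-1}d\mu'\Bigr)^{1/2}\le\delta Z+o(1),
\]
by \eqref{eq:time} and \eqref{eq:space}. Together with \eqref{eq:V}, this proves $V\le\delta Z$.
\end{proof}

We now allow smooth functions in place of the polynomials that define an expression, keeping the rule \eqref{eq:Gamma}. If we approximate these functions by polynomials in $C^1$ on compact sets, then $F$ and $\Gamma(F)$ converge uniformly on $X_j$. Hence \eqref{eq:poincare} remains valid for such smooth expressions.

Choose a smooth map $\nu:\R^3\to\R^3$ that commutes with rotations and equals $y/|y|$ for $|y|\ge\frac12$. The \emph{normalized block spins} are the vector-valued smooth expressions
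\[
 u_0=\nu(z),\qquad u_{j+1}=\nu(\overline{u_j}).
\]

\begin{theorem}[Running coupling]\label{thm:flow}
Suppose that $\delta\le(1-t)^2/8$, and define
\begin{equation}\label{eq:rho}
 \rho_0=1,\qquad\rho_{j+1}=\rho_j-\delta-2\delta^2/\rho_j .
\end{equation}
Then $\rho_j\ge(1-t)/2$ for $0\le j\le N$. On $Y_j$ we have $|u_j|=1$ and, for every unit vector $e$,
\begin{equation}\label{eq:flow}
 \Gamma(e\cdot u_j)\le\frac{1-(e\cdot u_j)^2}{\rho_j}.
\end{equation}
\end{theorem}

\begin{proof}
If $\rho_i\ge(1-t)/2$ for all $i<j$, then $\rho_j\ge1-t-4\delta/(1-t)\ge(1-t)/2$. This proves the first assertion.

The other assertions are clear for $j=0$. Assume them at level $j$, and let $\xi\in Y_{j+1}$. Put
\[
 a=\delta/\rho_j\le\tfrac14,\qquad m=\xi(u_j),\qquad \kappa(e)=\xi\bigl((e\cdot u_j)^2\bigr).
\]
Since $\xi$ is carried by $Y_j$, the values of $\kappa$ on any orthonormal basis add up to $1$. By \eqref{eq:poincare} and \eqref{eq:flow}, $\kappa(e)-(e\cdot m)^2\le a(1-\kappa(e))$. Equivalently,
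\begin{equation}\label{eq:kappa}
 (1+a)\kappa(e)\le a+(e\cdot m)^2 .
\end{equation}
Summing over a basis gives $|m|^2\ge1-2a\ge\frac12$. Hence $u_{j+1}(\xi)=m/|m|$ is a unit vector.

Let $e$ be a unit vector orthogonal to $m$. Complete it to an orthonormal basis and apply \eqref{eq:kappa} to the other two vectors. This gives $(1+a)(1-\kappa(e))\le2a+|m|^2$. The gradient of $e\cdot\nu$ at $m$ is $e/|m|$, so by \eqref{eq:Gamma},
\begin{align*}
 \Gamma(e\cdot u_{j+1})(\xi)=\frac{\xi(\Gamma(e\cdot u_j))}{|m|^2}
 \le\frac{1-\kappa(e)}{\rho_j|m|^2}
 &\le\frac{1+2a/|m|^2}{\rho_j(1+a)}\\
 &\le\frac1{\rho_j(1+a)(1-2a)}=\frac1{\rho_{j+1}} .
\end{align*}
For a general unit vector $e$, only its component orthogonal to $m$ enters the gradient of $e\cdot\nu$. This proves \eqref{eq:flow} at level $j+1$.
\end{proof}

\begin{remark}
As $\delta\to0$, the solution of \eqref{eq:rho} at length $R$ becomes $1-(\log R)/(\pi J)$. After multiplication by the bare stiffness $J/2$, this is Polyakov's one-loop law. The factor $1-2a$ accounts for the shortening of the block spin by two transverse modes. The factor $1+a$ is what is gained by discarding the longitudinal fluctuation. The difference $2-1$ is the Ricci curvature of the sphere, as in the perturbative calculation of Friedan \cite{Friedan}.
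\end{remark}

It remains to return from the block spins to the spins themselves.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the theorem fails for some $t$. Since $g\ge0$, there is then a sequence of admissible parameters with $J\to\infty$, and distances $r_J\le e^{t\pi J}$, such that $g(r_J)\to0$. Choose $N$ so that $\delta\le(1-t)^2/8$, and pass to a subsequence as in Proposition \ref{pro:limit}.

By Theorem \ref{thm:flow} and rotation invariance, the third component of $u_N$ has mean square $\frac13$ under $\Prob_N$. This component changes sign under the rotation by $\pi$ about the first axis. Approximate it uniformly by a polynomial expression of level $N$, and take the odd part of the latter. We obtain an odd expression $F$ with $\int F^2d\Prob_N\ge\frac14$. By Proposition \ref{pro:transfer}(b),
\[
 \lim\,(\wh F\Omega,U^{2R_N}\wh F\Omega)=\int F^2\,d\Prob_N\ge\tfrac14 .
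\]
On the other hand, the sites of $F$ and those of its translate are at distances between $2R_N$ and $6R_N$, and $r_J\le R_N$. Parts (iii) and (ii) of Lemma \ref{lem:basic} give
\[
 |(\wh F\Omega,U^{2R_N}\wh F\Omega)|\le C\max_{2R_N\le r\le6R_N}g(r)\le C\bigl(g(r_J)+J^{-1/2}\bigr)\longrightarrow0 .
\]
This is a contradiction.
\end{proof}

\begin{remark}
Because of the compactness argument, $c$ and $J_0$ are not explicit. The one-loop calculation predicts that $g(r)\to(1-t)^2$ when $(\log r)/(\pi J)\to t<1$. We have proved that all limit points are positive, but we have not identified them.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{The Haldane gap and the correlation length}

Let $d=1$, and let $\Delta_{J,L}$ be the difference between the two lowest eigenvalues of $H$. If $g_\infty$ is any pointwise limit point of $g$ as $L\to\infty$, define the correlation length $\xi_J\in[0,\infty]$ by $\xi_J^{-1}=-\limsup_{r\to\infty}r^{-1}\log g_\infty(r)$.

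\begin{corollary}\label{cor:gap}
For every $\epsilon>0$, all sufficiently large $J$, and all even $L\ge e^{\pi J}$,
\[
 \Delta_{J,L}\le e^{-(\pi-\epsilon)J},\qquad\xi_J\ge e^{(\pi-\epsilon)J}.
\]
\end{corollary}

\begin{proof}
Choose $t\in(0,1)$ with $t\pi>\pi-\epsilon$. The vectors $\psi^a=\sum_xn^a_x\Omega$ are orthogonal to the singlet $\Omega$. By Theorem \ref{thm:main} and the positivity of $g$,
\[
 \sum_a\|\psi^a\|^2=L\sum_{r=0}^{L-1}g(r)\ge cLe^{t\pi J}.
\]
Evaluating the double commutator and using $S_x\cdot S_{x+1}\ge-J(J+1)$, we find
\[
 \sum_a(\psi^a,(H-E_0)\psi^a)=-4E_0/J^2\le12L .
\]
Hence $\Delta_{J,L}\le12c^{-1}e^{-t\pi J}$.

Let $r_0$ be the largest odd integer not exceeding $e^{t\pi J}$. For odd $r\ge r_0$, log-convexity gives
\[
 g_\infty(r)\ge g_\infty(1)\bigl(g_\infty(r_0)/g_\infty(1)\bigr)^{(r-1)/(r_0-1)}.
\]
Since $c\le g_\infty(1)\le3$ and $g_\infty(r_0)\ge c$, we get $\xi_J^{-1}\le\log(3/c)/(r_0-1)$.
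\end{proof}

\subsection{N\'eel order in weakly coupled chains}

Let $d\ge2$. For integer $J$ one expects that the chains order only when $\gamma$ exceeds the inverse of the staggered susceptibility of a single chain \cite{ST}. According to \eqref{eq:haldane}, this threshold should be $e^{-(2\pi+o(1))J}$. We prove order for every smaller exponent.

\begin{corollary}\label{cor:neel}
For $d\ge2$ and $0<t<1$ there is $c'>0$ such that, for all sufficiently large $J$ and all $e^{-2t\pi J}\le\gamma\le1$,
\[
 m_*^2:=\liminf_{L\to\infty}\frac1{|\Lambda|^2}\sum_{x,y\in\Lambda}\omega(n_x\cdot n_y)\ge c'.
\]
\end{corollary}

\begin{proof}
We use the standard ground state infrared bound \cite{DLS,NP,KLS}. In our normalization it states that, for every nonzero momentum $k$ of the torus,
\[
 \sum_xe^{-ik\cdot x}\omega(n_0\cdot n_x)\le\frac{C}{J\sqrt{\mathcal E(k)}},\qquad
 \mathcal E(k)=1-\cos k_1+\gamma\sum_{i=2}^d(1-\cos k_i),
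\]
where $C$ depends only on $d$. For fixed $\gamma$, the Riemann sums of $\mathcal E^{-1/2}$ converge, since $d\ge2$. Also $\mathcal E(k)^{-1/2}\le C\gamma^{-1/4}|k_1k_2|^{-1/2}$. Separating the term $k=0$, we obtain for every integer $R\ge1$
\begin{align*}
 \liminf_{L\to\infty}\frac1{R^2}\sum_{y,y'=0}^{R-1}g(y-y')
 &\le m_*^2+\frac CJ\int_{[-\pi,\pi]^d}\frac{|D_R(k_1)|^2}{\sqrt{\mathcal E(k)}}\,dk\\
 &\le m_*^2+\frac{C}{J\gamma^{1/4}R^{1/2}} .
\end{align*}
If $\gamma\le1/J$, take $R=\lceil e^{t\pi J}\rceil$. The left side is at least $c$ by Theorem \ref{thm:main}, and the last term is at most $C/J$. If $\gamma>1/J$, take $R=1$. The left side is at least $1$, and the last term is at most $CJ^{-3/4}$.
\end{proof}

\appendix

\section{Proofs for Section \ref{sec:setup}}\label{sec:app}

\begin{proof}[Proof of Proposition \ref{pro:ir}]
We prove the inequality for time-ordered expectations in the state proportional to $e^{-\beta K}$, with $\beta>T$ and with constants independent of $\beta$. The proposition follows on letting $\beta\to\infty$. By H\"older's inequality for traces, the expectation of a time-ordered monomial in the $n_x^a$ has modulus at most $1$. Translation by $e_1$ composed with time reversal is an antiunitary symmetry of $K$ that maps $n_x$ to $n_{x+e_1}$. Hence the real parts of these expectations are invariant under translation by one site.

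Let $\Lambda_+=\{1\le x_1\le L/2\}$. The reflection $x_1\mapsto1-x_1$ composed with time reversal defines an antilinear multiplicative map $\vartheta$, which takes $n_x^a$, $x\in\Lambda_+$, to $n^a$ at the reflected site. We have
\[
 K=K_++\vartheta(K_+)-J\sum_{x\in\partial}\sum_a\vartheta(n^a_x)\,n^a_x,
\]
where $K_+$ acts in $\Lambda_+$ and $\partial=\{x_1=1\}\cup\{x_1=L/2\}$.

Let $\Sigma=\partial\times\{1,2,3\}\times[0,\beta]$, and write $n(s)=n_x^a(\tau)$ for $s=(x,a,\tau)$. For a time-ordered polynomial $X$ supported in $\Lambda_+$, define a vector $\Psi(X)$ in the boson Fock space over $L^2(\Sigma)$ by
\[
 \Psi(X)_k(s_1,\dots,s_k)=\Bigl(\frac{J^k}{k!\operatorname{Tr}e^{-\beta K}}\Bigr)^{1/2}\bigl\langle X\,n(s_1)\cdots n(s_k)\bigr\rangle_+ .
\]
Here $\langle\cdot\rangle_+$ is the unnormalized time-ordered trace in $\Lambda_+$ with generator $K_+$. Because of the factor $1/k!$, these vectors lie in the domain of every power of the number operator. The Dyson expansion in the bonds that cross the reflection planes gives
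\begin{equation}\label{eq:RP}
 \langle\vartheta(X)X'\rangle=(\Psi(X),\Psi(X')).
\end{equation}

Let $\alpha_i^a$ be $J^{-1/2}$ times the annihilation operator of the indicator function of $\{e_1\}\times\{a\}\times[i,i+1]$. From the definition of $\Psi$,
\[
 P(\alpha)\Psi(X)=\Psi(P[1]X),\qquad[\alpha_i^a,(\alpha_{i'}^{a'})^*]=J^{-1}\delta_{ii'}\delta_{aa'} .
\]
Let $b_y$ denote $\wh{\sh^yB}$ inserted at time $0$, and define
\[
 v_0=P(\alpha)^*\Psi(b_0),\qquad v_y=\Psi(P[y]\,b_y)\quad(1\le y\le L/4).
\]
Put $m_0=\|v_0\|^2$, and for $k\ge1$ put $m_k=\Re\langle\wh{B^-}(0)P[0]P[k-1]\,b_{k-1}\rangle$. Then
\begin{equation}\label{eq:hankel}
 \Re(v_y,v_{y'})=m_{y+y'}\qquad(0\le y,y'\le L/4).
\end{equation}
For $y,y'\ge1$ this follows from \eqref{eq:RP} and translation invariance. For $y=0$ and $y'\ge1$ it follows in the same way from $(v_0,v_{y'})=\langle\vartheta(b_0)P[1]P[y']\,b_{y'}\rangle$.

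By Wick's theorem,
\[
 m_0=\sum_{k\ge0}\frac{J^{-k}}{k!}\sum_{\iota_1,\dots,\iota_k}\bigl\|(\partial_{\iota_1}\cdots\partial_{\iota_k}P)(\alpha)\Psi(b_0)\bigr\|^2,
\]
where each $\iota$ runs over the pairs $(i,a)$. Put $\epsilon=\|\sh B-B\|_1$. By \eqref{eq:RP}, the term $k=0$ equals $m_2+O(\epsilon)$. The terms with $k\ge2$ add up to at most $CJ^{-2}\sigma(P)^2$. Therefore
\begin{equation}\label{eq:m0}
 m_0-m_2\le\frac1J\sum_i\langle\nabla_iP[0]\cdot\nabla_iP[1]\rangle_B+C\bigl(J^{-2}\sigma(P)^2+\epsilon\bigr).
\end{equation}
In particular all the $m_k$ are bounded.

It remains to propagate \eqref{eq:m0} along the chain. Let $v_y^\pm=v_y\pm v_{y+1}$ and $d^\pm_y=\|v_y^\pm\|^2-\|v_{y+1}^\pm\|^2$. By \eqref{eq:hankel},
\[
 d^\pm_y-d^\pm_{y+1}=\|v_y^\pm-v_{y+2}^\pm\|^2\ge0 .
\]
The sequences $d_y^\pm$ are thus nonincreasing, and their partial sums are bounded. It follows that $d_y^-\ge-C/L$ for $y\le L/8$. For these $y$,
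\begin{align*}
 m_{2y+1}-m_{2y+3}=\tfrac14(d_y^+-d_y^-)&\le\tfrac14(d_0^++d_0^-)+C/L\\
 &=\tfrac12(m_0-m_4)+C/L\le m_0-m_2+C/L .
\end{align*}
The last step uses $m_0-2m_2+m_4=\|v_0-v_2\|^2\ge0$. Now sum over $0\le y<x$. Since $m_1=\langle P[0]^2\rangle_B$ and $m_{2x+1}=\langle P[0]P[2x]\rangle_B+O(x\epsilon)$, the result follows from \eqref{eq:m0}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:energy}]
Let $V_y=(-1)^y\nabla_yQ$, and let $\mathcal D$ be the derivation defined by $\mathcal Dw_y=w_y\times V_y$. It is the Poisson bracket with $Q$. The commutator of two symmetrized monomials is $i/J$ times their symmetrized Poisson bracket, up to $O(J^{-2})$, and it vanishes if they share no site.

A pair of monomials of $Q$ contributes to $[\wh Q,[K,\wh Q]]$ only if their sets of sites are at distance at most one, and then only through a bounded number of bonds. The products of the coefficients of such pairs have absolute sum at most $C\sigma(Q)^2$. In particular, the transverse bonds contribute $O(\gamma\sigma(Q)^2/J)$. As $\gamma\le1/J$, we obtain
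\begin{equation}\label{eq:double}
 [\wh Q,[K,\wh Q]]=-\frac1J\sum_y\bigl(\mathcal D^2(w_y\cdot w_{y+1})\bigr)^{\wedge}+O\bigl(J^{-2}\sigma(Q)^2\bigr),
\end{equation}
and this operator has norm at most $\kappa:=C\sigma(Q)^2/J$.

Write $w,w',V,V'$ for $w_y,w_{y+1},V_y,V_{y+1}$, and put $W=V'-V$. Then $\mathcal D(w\cdot w')=W\cdot(w\times w')$, and
\begin{align*}
 \mathcal D^2(w\cdot w')&=(\mathcal DW)\cdot(w\times w')+W\cdot\bigl((w\times V)\times w'+w\times(w'\times V')\bigr)\\
 &=-|w\times W|^2+(w-w')\cdot Y_y ,
\end{align*}
where the $Y_y$ are polynomials with $\sum_y\|Y_y\|_1\le C\sigma(Q)^2$. By \eqref{eq:order} and Lemma \ref{lem:basic}(i), the terms containing $Y_y$ have total expectation $O(J^{-1/2}\sigma(Q)^2)$.

Next, $|w\times W|^2=|w|^2|W|^2-(w\cdot W)^2$, where $W=\pm(\nabla_yQ+\nabla_{y+1}Q)$. We have $n_y\cdot n_y=1+1/J$, and by \eqref{eq:order} the expectation of $\sum_y(w\cdot W)^2$ is at least $-C\sigma(Q)^2/J$. Since $(\wh Q\Omega,K\wh Q\Omega)$ is half the expectation of \eqref{eq:double}, this proves \eqref{eq:energy}.

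For \eqref{eq:comm}, Taylor's formula gives
\[
 0\le e^{is\wh Q}Ke^{-is\wh Q}\le K+is[\wh Q,K]+\tfrac12s^2\kappa
\]
for real $s$. Taking $s=\pm(\tau\kappa)^{-1/2}$, we find $\pm i[\wh Q,K]\le\sqrt{\tau\kappa}\,(K+\tau^{-1})$. For $0<u\le\tau$ we have $\|(K+\tau^{-1})^{1/2}e^{-uK}\|\le Cu^{-1/2}$. Duhamel's formula now yields
\[
 \|[\wh Q,e^{-\tau K}]\|\le C\sqrt{\tau\kappa}\int_0^\tau\frac{du}{\sqrt{u(\tau-u)}}=C\pi\sqrt{\tau\kappa}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
The N\'eel state has energy $-J^2(1+(d-1)\gamma)$ per site, and $S_x\cdot S_y\ge-J(J+1)$. Hence $g(1)\ge1-(d-1)/J$, and $\omega(|n_y-n_{y+1}|^2)\le2d/J$. To obtain (i), shift the factors of each monomial one at a time, using \eqref{eq:order} to bring the shifted factor next to $\Omega$.

For (iii), represent each spin as the symmetric part of $2J$ spins $\frac12$, which we call constituents. Then $n_x$ is the average of the staggered Pauli vectors of the constituents at $x$. A valence bond vector $\mathcal V$ is a product of singlets ${\uparrow\downarrow}-{\downarrow\uparrow}$ along a perfect matching of the constituents on the even sublattice with those on the odd sublattice, the even one being written first. These vectors span the space of singlets.

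The cone that they generate is closed. It is preserved by permutations of the constituents at a site, and by the singlet projection on any pair consisting of an even and an odd constituent. Up to a constant, $-H$ is a positive combination of such projections. Choose $\mathcal V$ with $(\Omega,\mathcal V)\ne0$, symmetrize it at each site, apply $e^{-\beta K}$, and let $\beta\to\infty$. This shows that, up to a phase, $\Omega$ lies in the cone.

All overlaps $(\mathcal V',\mathcal V)$ are positive. So $\omega$ is a convex combination of the functionals $(\mathcal V',\,\cdot\;\mathcal V)/(\mathcal V',\mathcal V)$. The two matchings together form a collection of loops. On a product of staggered Pauli matrices, such a functional equals the product over the loops of the normalized traces of the Pauli matrices on each loop, taken in order. In particular, for $y\ne y'$, the number $g(y'-y)/3$ is the probability that uniformly chosen constituents at $y$ and $y'$ lie on the same loop. Thus $g\ge0$.

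Now expand a monomial of $Q$ and a monomial of $Q'$ into constituents. Each resulting term has modulus at most $1$. If no loop meets both groups of constituents, the term vanishes, since conjugation by the first Pauli matrix on the loops of the first group changes its sign. A union bound over the pairs of factors proves (iii).

Finally, \eqref{eq:RP} shows that the matrix $(g(y+y'-1))_{1\le y,y'\le L/2}$ is positive semidefinite. Hence $g(2y+1)^2\le g(2y-1)g(2y+3)$. The sequence in (ii) is therefore log-convex, and so convex. Since $g(r)=g(L-r)$, it is nonincreasing up to $L/2$. By (i), $|g(r+1)-g(r)|\le CJ^{-1/2}$, which completes the proof of (ii).
\end{proof}

\end{document}
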